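\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Qbar}{\overline{\Q}}
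\newcommand{\Mbar}{\overline{M}}
\newcommand{\Ghat}{\widehat{G}}
\newcommand{\Ohat}{\widehat{\cO}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vcd}{vcd}

\title{Apartment classes of Chevalley groups over number rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rings of $S$-integers in number fields over which the Steinberg module of $\Sp_{2n}$, or of any other simply connected Chevalley group, is generated by integral apartment classes. They are the principal ideal domains, with four imaginary quadratic exceptions. The proof needs no Euclidean algorithm and no form of the Riemann hypothesis. For a number field of class number $h$ that is not imaginary quadratic, we show that the top-degree rational cohomology of such a group of rank $r$ has dimension exactly $(h-1)^r$. We also show that over general principal ideal domains, integral generation is not detected by $\SL_2$.
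\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be an integral domain with fraction field $K$ and let $G$ be a simply connected Chevalley group scheme of rank $r\geq 1$. The guiding example is $G=\Sp_{2n}$, where $r=n$ and the Tits building of $G(K)$ is the poset of nonzero isotropic subspaces of $K^{2n}$. By the Solomon--Tits theorem \cite{Sol}, the reduced homology of the building is concentrated in degree $r-1$. This homology group is the \emph{Steinberg module} $\St=\St(G)$. The standard apartment $\Sigma$ has a fundamental class $[\Sigma]\in\St$, whose $G(R)$-translates are the \emph{integral apartment classes}. We ask when they generate, that is, when the map
\[
[-]\colon \Z[G(R)]\longrightarrow \St,\qquad g\longmapsto g[\Sigma]
\]
is surjective.

Gunnells \cite{Gun} proved surjectivity for $\Sp_{2n}$ over Euclidean number rings, and Br\"uck--Sroka \cite{BS} found a topological proof for $\Sp_{2n}(\Z)$. Our main result answers the question for all rings of $S$-integers and all types. We write $E_2(R)\leq \SL_2(R)$ for the subgroup generated by elementary matrices.

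\begin{theorem}\label{thm:main}
Let $\cO$ be a ring of $S$-integers in a number field $K$. For every $G$ as above, the following are equivalent.
\begin{enumerate}
\item The map $[-]\colon\Z[G(\cO)]\to\St$ is surjective.
\item $E_2(\cO)$ acts transitively on $\PP^1(K)$.
\item $\cO$ is a principal ideal domain, and it is not the ring of integers of $\Q(\sqrt{d})$ for $d\in\{-19,-43,-67,-163\}$.
\end{enumerate}
\end{theorem}

Outside type $\mathtt{A}$, the earlier positive results assume a Euclidean algorithm. The Euclidean case is due to Ash--Rudolph \cite{AR} for $\SL_n$, to Gunnells for $\Sp_{2n}$, to T\'oth \cite{Tot} for all types except $\mathtt{G}_2$, $\mathtt{F}_4$, $\mathtt{E}_8$, and to Gentili \cite{Gen} for these three. For $\SL_n$, Church--Farb--Putman \cite{CFP} showed that class number one is necessary, and that it is sufficient if $S$ contains a non-complex place. Miller--Patzt--Wilson--Yasaki \cite{MPWY} excluded the four exceptional rings for $\SL_n$. They deduced the classification in type $\mathtt A$ from the generalized Riemann hypothesis, under which number rings of class number one with infinitely many units are Euclidean \cite{Wei}. Recently announced zero-free half-planes have been used to prove further rings Euclidean \cite{Gro}. We use no input of this kind. To our knowledge, Theorem \ref{thm:main} is new even for $\SL_n$ over general totally imaginary fields.

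The main application of integral generation is to cohomology. Let $\cO_K$ be the ring of integers of $K$. Borel--Serre duality \cite{BoSe} identifies $H^{\vcd}(G(\cO_K);\Q)$ with the coinvariants of $\St\otimes\Q$, and these vanish if $[-]$ is surjective \cite{BSS}. Our methods compute them for every class number.

\begin{theorem}\label{thm:top}
Suppose that $\cO$ has infinitely many units and class number $h$. Then $(\St\otimes\Q)_{G(\cO)}$ has dimension $(h-1)^r$. Hence, if $K$ is a number field of class number $h$ that is not imaginary quadratic, then
\[
\dim H^{\vcd}(G(\cO_K);\Q)=(h-1)^r .
\]
\end{theorem}

The case $K=\Q$ is part of the vanishing result just quoted. The inequality ``$\geq$'' was proved by Church--Farb--Putman \cite{CFP} for $\SL_n$ and by Br\"uck--Himes \cite{BH} for $\Sp_{2n}$; see also \cite{MPP}. Theorem \ref{thm:top} shows that their bounds are attained. Imaginary quadratic fields must be excluded, because the bound can be exceeded there \cite{MPWY}.

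Condition (2) of Theorem \ref{thm:main} is condition (1) for $\SL_2$, and it is necessary over every domain (Lemma \ref{lem:necessary}). One might therefore hope that it is always sufficient. This is false, even for principal ideal domains.

\begin{theorem}\label{thm:example}
There is a principal ideal domain $R$ with $\SL_2(R)=E_2(R)$ such that $[-]\colon\Z[G(R)]\to\St$ is not surjective whenever the Dynkin diagram of $G$ has a subdiagram of type $\mathtt{A}_2$. This includes $\SL_n$ and $\Sp_{2n}$ for all $n\geq3$.
\end{theorem}

We take two ideas from T\'oth \cite{Tot}: to work with a presentation of $\St$, and to invert one prime at a time. His argument, like Gentili's, needs primes whose nonzero residues are all represented by units. We replace their commutator calculations by a short argument in the Bruhat--Tits building, and then show how to do without such primes. The arithmetic input is the solution of the congruence subgroup problem. Results of this kind also enter \cite{CFP}, and van der Kallen's stability theorem for $K_2$ \cite{vdK} is a close relative of the case $G=\SL_3$.

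\textbf{Outline.} Section \ref{sec:symbols} introduces symbols and the reduction step at a single prime. Section \ref{sec:arith} collects what we need about arithmetic subgroups. Sections \ref{sec:main}, \ref{sec:top} and \ref{sec:example} contain the proofs of Theorems \ref{thm:main}, \ref{thm:top} and \ref{thm:example}, respectively.

\section{Symbols and the Bruhat--Tits building}\label{sec:symbols}

This section explains how to move an apartment towards a given alcove at one prime. Here $K$ is an arbitrary field.

\begin{notation}
Let $\Phi$ be the root system of $G$, which may be reducible. Let $T$ be the standard maximal torus, $N$ its normalizer and $W$ the Weyl group, with reflections $\sigma_\alpha$. Each root $\alpha$ gives a homomorphism $\varphi_\alpha\colon\SL_2\to G$. We denote the images of
\[
\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&0\\t&1\end{pmatrix},\quad
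\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\quad
\begin{pmatrix}0&1\\-1&0\end{pmatrix}
\]
by $x_\alpha(t)$, $x_{-\alpha}(t)$, $\alpha^\vee(t)$ and $w_\alpha$, and put $X_\alpha=x_\alpha(K)$. A set of roots is \emph{closed} if it contains every root that is a sum of two of its elements. A \emph{subsystem} is a closed set $\Psi=-\Psi$, possibly empty. We put $G_\Psi=\langle X_\alpha:\alpha\in\Psi\rangle$. This is the image of $H(K)$, where $H$ is the simply connected group with root system $\Psi$.
\end{notation}

\begin{definition}
An element $s$ of a $G(K)$-module is a \emph{symbol} if $ns=\sgn(n)s$ for all $n\in N(K)$ and
\begin{equation}\label{eq:three}
s=x_\alpha(t)s+x_{-\alpha}(t^{-1})s\qquad\text{for all }\alpha\in\Phi,\ t\in K^\times .
\end{equation}
\end{definition}

\begin{theorem}[{Solomon--Tits \cite{Sol}, T\'oth \cite[Theorem 2]{Tot}}]\label{thm:pres}
The class $[\Sigma]$ is a symbol and generates the $G(K)$-module $\St$. For every symbol $s\in V$ there is a $G(K)$-map $\St\to V$ with $[\Sigma]\mapsto s$.
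\end{theorem}

The reducible case follows from the irreducible one by taking tensor products. Note that a symbol for $G$ is also a symbol for the group $H$ of any subsystem.

Given a symbol $s$ and a root $\alpha$, we define $[\xi,\eta]_\alpha$ for $\xi,\eta\in\PP^1(K)$ by $[\xi,\xi]_\alpha=0$ and $[x\infty,x0]_\alpha=\varphi_\alpha(x)s$ for $x\in\SL_2(K)$. The defining relations give
\[
[\xi,\eta]_\alpha+[\eta,\zeta]_\alpha=[\xi,\zeta]_\alpha .
\]
Conversely, suppose that $s=f-w_\alpha f$, where $f$ is fixed by $X_\alpha$ and $\alpha^\vee(K^\times)$. We then call $f$ an \emph{$\alpha$-potential} of $s$. In this case \eqref{eq:three} holds for $\alpha$, because $x_{-\alpha}(t^{-1})$ fixes $w_\alpha f$ and $x_\alpha(t)w_\alpha f=x_{-\alpha}(t^{-1})f$.

Groups will always act on functions by right translation, $(yF)(x)=F(xy)$.

\begin{lemma}\label{lem:potential}
Let $F$ be a function from $\SL_2(K)$ to an abelian group that is a symbol and is left invariant under a subgroup $\Delta$. Then $F$ has a potential $f$ with $f(\delta x)=f(\delta)+f(x)$ for all $\delta\in\Delta$ and $x\in \SL_2(K)$.
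\end{lemma}

\begin{proof}
The value of the function $[\xi,\eta]$ at $1$ depends only on the $\Delta$-orbit of $(\xi,\eta)$. Take $f(x)=[x\infty,\infty](1)$.
\end{proof}

Let $p$ be a discrete valuation of $K$, with completion $K_p\supset\cO_p$. We write $\cB_p$ for the Bruhat--Tits building of $G(K_p)$, $\cA_p$ for its standard apartment and $o_p\in \cA_p$ for the vertex with stabilizer $G(\cO_p)$. We use the following standard facts \cite{BT}. The action preserves types and has open stabilizers. The group $N(K)$ acts on $\cA_p$ as the affine Weyl group, and $T(\cO_p)$ acts trivially on $\cA_p$. The stabilizer of an alcove of $\cA_p$ is generated by $T(\cO_p)$ and the affine root groups fixing it. Finally:
\begin{itemize}
\item[(B)] Let $c\not\subset\cA_p$ be an alcove with a panel on a wall of $\cA_p$ that belongs to the root $\alpha$. Then there is $t_0\in K_p^\times$ such that $c$ lies in both $x_\alpha(t)\cA_p$ and $x_{-\alpha}(t^{-1})\cA_p$ whenever $t/t_0\equiv1\bmod p$.
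\end{itemize}
Indeed, $\varphi_\alpha(\SL_2(K_p))\cA_p$ is the product of a tree with a Euclidean space. The alcove $c$ lies over an edge that branches off the line from $\infty$ to $0$, and the values $t$ in question are the ends beyond this edge.

The next lemma, for $D=1$, is a form of \cite[Theorem 3]{Tot} and its extension in \cite{Gen}. The group $D$ will later make up for missing units.

\begin{lemma}\label{lem:oneprime}
Let $R$ be a principal ideal domain with fraction field $K$, let $p\in R$ be prime and let $c\subset\cA_p$ be an alcove. Let $\Ghat\supseteq G(K)$ be a group with a homomorphism to $G(K_p)$ extending the inclusion, and let $s$ be a symbol in a $\Ghat$-module. Suppose that $D\leq\Ghat$ fixes $s$ and maps into $T(\cO_p)$, and that $\alpha(D)$ and $R^\times$ together generate $(R/p)^\times$ for every root $\alpha$. Then
\[
\Z[\cG]s=\Z[\cG_c]s
\]
for every subgroup $\cG\leq \Ghat$ containing $D$ and $G(R[1/p])$, where $\cG_c$ is the stabilizer of $c$.
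\end{lemma}

\begin{proof}
For $g\in\cG$, we show that $gs\in\Z[\cG_c]s$ by induction on the gallery distance from $g\cA_p$ to $c$. If $c\subset g\cA_p$, then $gn\in\cG_c$ for some $n\in N(R[1/p])$, and $gs=\pm gns$. Otherwise, apply (B) to the second alcove of a shortest gallery from $\cA_p$ to $g^{-1}c$. This gives $\alpha$ and $t_0$. By assumption, there are $d\in D$ and $t\in R[1/p]^\times$ with $\alpha(d)t/t_0\equiv1\bmod p$. Now
\[
gs=gds=gd\,x_\alpha(t)s+gd\,x_{-\alpha}(t^{-1})s,
\]
and both $gd\,x_\alpha(t)\cA_p$ and $gd\,x_{-\alpha}(t^{-1})\cA_p$ are closer to $c$.
\end{proof}

Call a prime $p$ of $R$ \emph{small} if $R^\times\to(R/p)^\times$ is surjective.

\begin{corollary}\label{cor:small}
Let $s$ be a symbol and $V=\Z[G(K)]s$.
\begin{enumerate}
\item For every discrete valuation $p$ and every alcove $c\subset\cA_p$, the group $V$ is spanned by the $gs$ with $g\in G(K)$ fixing $c$.
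\item Let $R$ be a principal ideal domain with fraction field $K$ such that every localization $R'\neq K$ has a small prime. Then $V=\Z[G(R)]s$. This applies if $R$ is semilocal or Euclidean.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Lemma \ref{lem:oneprime} to the valuation ring, with $D=1$. For (2), Zorn's lemma gives a maximal localization $R'$ with $\Z[G(R')]s=\Z[G(R)]s$. By Lemma \ref{lem:oneprime}, applied to an alcove containing $o_p$, the ring $R'$ has no small prime $p$. So $R'=K$.

If $R$ is semilocal, all primes are small by the Chinese remainder theorem. If $R$ is Euclidean, choose $p\in R\setminus\{0\}$ of least Euclidean value among the non-units of $R'$. Division with remainder shows that every element of $R'$ is congruent modulo $p$ to zero or to a unit, so $p$ is a small prime of $R'$.
\end{proof}

We finish with the necessary condition. For $\SL_n$ over principal ideal domains, its second assertion is proved in \cite{MPWY}.

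\begin{lemma}\label{lem:necessary}
Let $R$ be a domain with fraction field $K$. If $[-]\colon\Z[G(R)]\to\St$ is surjective, then the same holds for the simply connected group $H$ of every nonempty subdiagram of the Dynkin diagram. In particular, $E_2(R)$ is transitive on $\PP^1(K)$.
\end{lemma}

\begin{proof}
Let $P$ be the corresponding standard parabolic subgroup, $U_P$ its unipotent radical and $\tau\subset\Sigma$ its simplex. The link of $\tau$ is the building of $H(K)$. Discarding all chambers that do not contain $\tau$ defines a $P(K)$-map $\St\to\St(H)$. It preserves the standard apartment class, so it is onto. Let $g\in G(R)$. If $\tau\not\subset g\Sigma$, then $g[\Sigma]$ maps to zero. Otherwise $gn\in P(R)=U_P(R)H(R)T(R)$ for some $n\in N(\Z)$. Since $U_P$ acts trivially on the link, $g[\Sigma]$ maps to an integral apartment class of $H$.

For $H=\SL_2$, surjectivity means that the graph on $\PP^1(K)$ with edges $\{g\infty,g0\}$, $g\in\SL_2(R)$, is connected. The neighbours of $\infty$ are the elements of $R$, so the component of $\infty$ is $E_2(R)\infty$.
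\end{proof}

\section{Arithmetic subgroups}\label{sec:arith}

In this section, $\cO$ is a ring of $S$-integers with infinitely many units in a number field $K$. A \emph{prime} is a nonzero prime ideal of $\cO$. We write $\Ad$ for the restricted product of the $K_p$ over all primes and put $\Ohat=\prod_p\cO_p$. A subgroup of $G(K)$ is \emph{arithmetic} if it is commensurable with $G(\cO)$; this property is preserved by conjugation. Let $\Ghat$ be the completion of $G(K)$ with respect to its arithmetic subgroups, and let $m$ be the number of roots of unity in $K$.

\begin{theorem}\label{thm:input}\leavevmode
\begin{enumerate}
\item \textup{(Borel--Serre \cite{BoSe,BoSe2})} Every arithmetic subgroup $\Gamma$ is finitely generated, and $\St$ is a finitely generated $\Gamma$-module.
\item \textup{(Vaserstein, Liehl, Tits \cite{Vas,Lie,Tit})} For every nonzero ideal $\mathfrak a\subseteq\cO$, the group $E(\mathfrak a)=\langle x_\alpha(\mathfrak a):\alpha\in\Phi\rangle$ has finite index in $G(\cO)$.
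\item \textup{(Bass--Milnor--Serre, Matsumoto, Serre \cite{BMS,Mat,Ser})} The map $\Ghat\to G(\Ad)$ is an open surjection. Its kernel $C$ is finite, central and of exponent dividing $m$.
\end{enumerate}
\end{theorem}

We record two standard consequences of the commutator relations.

\begin{lemma}\label{lem:fab}
Every arithmetic subgroup $\Gamma$ has finite abelianization.
\end{lemma}

\begin{proof}
There are a nonzero ideal $\mathfrak a$ and a unit $u$ of infinite order such that $\Gamma$ contains $E(\mathfrak a)$ and all $\alpha^\vee(u)$. Its commutator subgroup then contains $E((u^2-1)\mathfrak a)$.
\end{proof}

\begin{lemma}\label{lem:closed}
Let $\Delta\leq G(K)$. The set of roots $\alpha$ such that $x_\alpha(\mathfrak a)\subseteq\Delta$ for some nonzero ideal $\mathfrak a$ is closed.
\end{lemma}

\begin{proof}
Suppose that $x_\alpha(\mathfrak a),x_\beta(\mathfrak a)\subseteq\Delta$ and $\alpha+\beta\in\Phi$. Let $\Omega$ be the smallest closed set containing $\alpha$ and $\beta$. We show that every $\gamma=i\alpha+j\beta\in\Omega$ has the required property, by descending induction on the height $i+j$. In characteristic zero, the root vector $e_\gamma$ is a nonzero multiple of an iterated bracket of $e_\alpha$ and $e_\beta$. Form the corresponding iterated commutator of root elements, with one parameter $t\in\mathfrak a$ and all others equal to a fixed nonzero element of $\mathfrak a$. It lies in $\Delta$ and equals $x_\gamma(bt)\prod x_{\gamma'}(P_{\gamma'}(t))$, where $b\neq0$, the $\gamma'\in\Omega$ have larger height and $P_{\gamma'}\in t\cO[t]$. By induction, all factors but the first lie in $\Delta$ for $t$ in some nonzero ideal. Hence so does the first.
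\end{proof}

\section{Integral generation without a Euclidean algorithm}\label{sec:main}

We now prove Theorem \ref{thm:main}. The strategy is to show first that the cokernel of $[-]$ is a finitely generated abelian group, and then that it has no quotient of prime order. This is achieved by the following two propositions. In both, $\cO$ is a principal ideal domain with infinitely many units.

\begin{proposition}\label{prop:first}
Suppose that $[-]$ is surjective over $\cO$ for the group $H$ of every proper subsystem of $\Phi$. Then all $G(\cO)$-orbits in the cokernel of $[-]\colon\Z[G(\cO)]\to\St$ are finite.
\end{proposition}

\begin{proposition}\label{prop:second}
Let $\ell$ be a prime number. A homomorphism $\lambda\colon\St\to\FF_\ell$ that is invariant under an arithmetic subgroup and vanishes on all integral apartment classes is zero.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
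Lemma \ref{lem:necessary} shows that (1) implies (2). If (2) holds, then every ideal with two generators is principal and $\SL_2(\cO)=E_2(\cO)$. The latter fails for the four listed rings by Cohn \cite[Theorem 6.1]{Coh}. So (3) holds.

Assume (3). If $\cO^\times$ is finite, then $\cO$ is $\Z$ or one of the five Euclidean imaginary quadratic rings, by the solution of the class number one problem \cite{Sta}. Corollary \ref{cor:small} then gives (1). If $\cO^\times$ is infinite, we induct on $|\Phi|$, the case $\Phi=\emptyset$ being trivial. By Proposition \ref{prop:first} and Theorem \ref{thm:input}(1), the cokernel of $[-]$ is a finitely generated abelian group on which an arithmetic subgroup acts trivially. By Proposition \ref{prop:second} it has no quotient of prime order, so it is zero.
\end{proof}

\subsection{Proof of Proposition \ref{prop:first}}

To set up an induction, we allow the vertices $o_p$ to move.

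\begin{definition}
A \emph{position} is a family $z=(z_p)$ of facets $z_p\subset\cB_p$ with $z_p=o_p$ for almost all primes $p$. Let $g\in G(K)$ and let $\Psi$ be a subsystem. The pair $(g,\Psi)$ is \emph{adapted} to $z$ if $z_p\subset gG_\Psi\cA_p$ for all $p$. We call $g$ adapted to $z$ if $(g,\emptyset)$ is. Given a symbol $s$, let $M(z)$ be the span of all $gs$ such that $(g,\Psi)$ is adapted to $z$ for some $\Psi\neq\Phi$.
\end{definition}

\begin{lemma}\label{lem:localglobal}
If $(g,\Psi)$ is adapted to $z$, then $gy$ is adapted to $z$ for some $y\in G_\Psi$.
\end{lemma}

\begin{proof}
Outside a finite set $P$ of primes we have $g^{-1}z_p=o_p$. For $p\in P$, choose $y_p\in G_\Psi$ with $g^{-1}z_p\subset y_p\cA_p$. This is a $p$-adically open condition on $y_p$. Write all $y_p$ as products of root elements along one common sequence of roots in $\Psi$. We obtain $y$ by approximating the parameters simultaneously by elements of $K$ that are integral outside $P$.
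\end{proof}

The next lemma is the source of finite orbits. Informally, if each half of an apartment can be completed to an apartment whose class vanishes, then the class of the given apartment has a large stabilizer.

\begin{lemma}\label{lem:halves}
Let $s\in V$ be a symbol, $\Gamma$ an arithmetic subgroup and $M\subseteq V$ a $\Gamma$-submodule. Suppose that $gx_\alpha(t)s$ and $gx_{-\alpha}(t')s$ lie in $M$ for some $g\in G(K)$ and $t,t'\in K$. Then, for some nonzero ideal $\mathfrak a$, the groups $gx_{\pm\alpha}(\mathfrak a)g^{-1}$ lie in $\Gamma$ and fix $gs$ modulo $M$.
\end{lemma}

\begin{proof}
After translating by $g^{-1}$, we may assume that $g=1$. Put $\xi\sim\eta$ if $[\xi,\eta]_\alpha\in M$. This is an equivalence relation on $\PP^1(K)$, invariant under the arithmetic group $\Delta=\varphi_\alpha^{-1}(\Gamma)$. We have $\infty\sim t$, so the stabilizer in $\Delta$ of the class of $\infty$ contains the stabilizers of two distinct points. It has finite index by Theorem \ref{thm:input}(2) for $\SL_2$. The same holds for the class of $0$. If $\delta\in\Delta$ stabilizes both classes, then
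\[
\varphi_\alpha(\delta)s-s=[\delta\infty,\infty]_\alpha+[0,\delta0]_\alpha\in M.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:finite}
Let $s$ be a symbol, $V=\Z[G(K)]s$ and $\Gamma$ an arithmetic subgroup. If a $\Gamma$-submodule $M\subseteq V$ contains $M(z)$ for some position $z$, then all $\Gamma$-orbits in $V/M$ are finite.
\end{lemma}

\begin{proof}
We induct on $|\Phi|$; there is nothing to prove if $\Phi=\emptyset$. Let $\Mbar\subseteq V$ be the submodule of elements that have finite orbit modulo $M$. We have to show that $\Mbar=V$.

\emph{Step 1: $V/\Mbar$ has no nonzero finite orbits.} Suppose that $(\gamma-1)v\in\Mbar$ for all $\gamma$ in a finite index subgroup $\Gamma_1$. As $\Gamma_1$ is finitely generated, these elements lie in a finitely generated $\Gamma_1$-submodule of $\Mbar/M$. A finite index subgroup $\Gamma_2\leq\Gamma_1$ acts trivially on it. Then $\gamma\mapsto(\gamma-1)v$ is a homomorphism $\Gamma_2\to\Mbar/M$. Its image is finite by Lemma \ref{lem:fab}, so $v\in\Mbar$.

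\emph{Step 2: Reduction to crossing one panel.} Call a position $z$ \emph{good} if $M(z)\subseteq\Mbar$. A good position exists, and it stays good if one of its facets is replaced by an alcove containing it. We will prove the following.
\begin{itemize}
\item[$(*)$] Let $z$ be good. Suppose that $z'$ agrees with $z$ except at one prime $p$, where $z_p$ and $z'_p$ are adjacent alcoves. Then $z'$ is good.
\end{itemize}
This suffices. Indeed, any $g\in G(K)$ satisfies $z_p\subset g\cA_p$ for almost all $p$. Following galleries at the remaining primes, we reach a good position to which $g$ is adapted. So $gs\in\Mbar$.

To prove $(*)$, we show by induction on $|\Psi|$ that $gs\in\Mbar$ if $(g,\Psi)$ is adapted to $z'$ and $\Psi\neq\Phi$. By Lemma \ref{lem:localglobal}, we may translate $z$, $z'$ and $\Mbar$ and conjugate $\Gamma$ so that $z'_q\subset\cA_q$ for all $q$ and $g\in G_\Psi$. It remains to show that $G_\Psi s\subseteq\Mbar$.

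\emph{Step 3: The roots in $\Psi$.} Let $j\colon H\to G$ be the homomorphism from the simply connected group of $\Psi$. The standard apartment of $H(K_q)$ is a quotient of $\cA_q$. We define a position $z^H$ for $H$ as follows. If $z'_q=o_q$, let $z^H_q$ be the standard vertex. Otherwise, let it be an alcove of the standard apartment whose closure contains the image of $z'_q$. In both cases, $j$ maps the stabilizer of $z_q^H$ into the stabilizer of $z'_q$. An element of $H(K)$ whose apartment at $q$ contains $z^H_q$ is the product of an element of this stabilizer and an element normalizing the torus. It follows that if $(y,\Psi')$ is adapted to $z^H$, then $(j(y),\Psi')$ is adapted to $z'$.

By the induction on $|\Psi|$, we get $M(z^H)\subseteq\Mbar$. By the induction on $|\Phi|$, the lemma applies to $H$ and $\Mbar\cap\Z[G_\Psi]s$. So for each $g\in G_\Psi$ there is a nonzero ideal $\mathfrak a$ such that
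\begin{equation}\label{eq:stab}
gx_\beta(\mathfrak a)g^{-1}\text{ lies in $\Gamma$ and fixes $gs$ modulo $\Mbar$}
\end{equation}
for all $\beta\in\Psi$.

\emph{Step 4: The root of the panel.} By Corollary \ref{cor:small}(1) for $H$, it is enough to show that $gs\in\Mbar$ for those $g\in G_\Psi$ that fix $z'_p$. Then $g^{-1}z_p$ is adjacent to $z'_p$. Let $\alpha$ be a root belonging to the wall of $\cA_p$ through their common panel. There is $t\in K_p$ with $g^{-1}z_p\subset x_\alpha(t)\cA_p$: use (B), or $t=0$ if $g^{-1}z_p\subset\cA_p$. This is an open condition on $t$. By approximation, we may therefore choose $t\in K$ such that, in addition, $x_\alpha(t)$ fixes $g^{-1}z_q$ for all $q\neq p$. For these $q$ we have $g^{-1}z_q\subset G_\Psi\cA_q$. Hence $(gx_\alpha(t),\Psi)$ is adapted to $z$. In the same way, $(gx_{-\alpha}(t'),\Psi)$ is adapted to $z$ for some $t'\in K$.

Let $\Psi^+$ be the smallest closed set containing $\Psi$ and $\pm\alpha$. It is a subsystem, and $(g,\Psi^+)$ is adapted to $z$. If $\Psi^+\neq\Phi$, then $gs\in\Mbar$ because $z$ is good. Suppose that $\Psi^+=\Phi$. Since $z$ is good, Lemma \ref{lem:halves} gives \eqref{eq:stab} for $\beta=\pm\alpha$, after shrinking $\mathfrak a$. Lemma \ref{lem:closed} then gives it for all roots. By Theorem \ref{thm:input}(2), the orbit of $gs$ in $V/\Mbar$ is finite. So $gs\in\Mbar$ by Step 1.
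\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:first}]
Let $s=[\Sigma]$ and $z=(o_p)$. Suppose that $g$ is adapted to $z$. Each $g^{-1}o_p$ is a vertex of $\cA_p$ of the same type as $o_p$, so it lies in $T(K_p)o_p$. As $\cO$ is a principal ideal domain, there is one $t\in T(K)$ with $g^{-1}o_p=to_p$ for all $p$. Thus $g\in G(\cO)T(K)$. The group $T(K)$ fixes $s$ and normalizes each $G_\Psi$. By Lemma \ref{lem:localglobal}, $M(z)$ is therefore spanned by the sets $G(\cO)G_\Psi s$ with $\Psi\neq\Phi$. By hypothesis these lie in $M=\Z[G(\cO)]s$, and Lemma \ref{lem:finite} applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop:second}}

Let $\cF(G)$ be the $\Ghat$-module of functions $\Ghat\to\FF_\ell$ that are left invariant under some open subgroup. The function $g\mapsto\lambda(g[\Sigma])$ extends to a symbol $F\in\cF(G)$ that vanishes on $G(\cO)$. We must show that $F=0$.

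For a prime $p$, let $\mu_p\leq\cO_p^\times$ be the group of roots of unity whose order is prime to $\ell m$ and to the residue characteristic. Its order is odd, since $m$ is even. The subgroup of $T(K_p)\leq G(\Ad)$ generated by all $\alpha^\vee(\mu_p)$ has order prime to $|C|$. It therefore has a unique lift $D_p\leq\Ghat$, and $N(K)$ normalizes $D_p$.

\begin{lemma}\label{lem:average}
For almost all primes $p$, the group $D_p$ fixes $F$.
\end{lemma}

\begin{proof}
Let $e\in\FF_\ell[D_p]$ be the averaging idempotent. We first show that $eF$ is a symbol. As $e$ commutes with $N(K)$, only \eqref{eq:three} has to be checked.

Suppose first that $G=\SL_2$. The potential $f$ of Lemma \ref{lem:potential} is left invariant under the kernel of a homomorphism from an arithmetic group to $\FF_\ell$. So $f\in\cF(G)$, and $f$ is fixed by the closure $\overline X_\alpha$ of $X_\alpha$. The preimage of $x_\alpha(\Ad)$ in $\Ghat$ is $C\overline X_\alpha$. For $d\in D_p$ and $t\in K$ it follows that
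\[
d^{-1}x_\alpha(t)d=\bigl(d^{-1}x_\alpha(t/m)d\bigr)^m\in\overline X_\alpha .
\]
Hence $ef$ is a potential of $eF$, and $eF$ is a symbol. This applies to every symbol in $\cF(\SL_2)$.

For general $G$, fix a root $\alpha$. Squaring is bijective on $\mu_p$, so $D_p=D^\alpha\times D'$, where $D^\alpha$ lifts $\alpha^\vee(\mu_p)$ and $D'$ is the kernel of $\alpha$. Write $e=e^\alpha e'$ accordingly. For $d\in D'$, the commutator $x\mapsto[d,\varphi_\alpha(x)]$ is a homomorphism from the perfect group $\SL_2(K)$ to $C$, so it is trivial. Thus $e'F$ is a symbol for $\varphi_\alpha(\SL_2(K))$. The map $\varphi_\alpha$ extends to the completions and takes the group $D_p$ of $\SL_2$ onto $D^\alpha$. Applying the previous paragraph to the functions $x\mapsto(e'F)(g\varphi_\alpha(x))$, for all $g\in\Ghat$, shows that $e^\alpha e'F$ satisfies \eqref{eq:three} for $\alpha$.

Now let $U$ be an open subgroup under which $F$ is left invariant. For almost all $p$, its image in $G(\Ad)$ contains $G(\cO_p)$. Fix such a $p$, let $d\in D_p$ and let $g\in G(K)$ be integral at $p$. Then $gdg^{-1}\in UC$, so its $m$-th power lies in $U$. Its order is prime to $m$, so $gdg^{-1}\in U$ and $F(gd)=F(g)$. The symbol $F-eF$ therefore vanishes at all such $g$. By Corollary \ref{cor:small}(1) it vanishes on the dense subgroup $G(K)$. Hence $F=eF$.
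\end{proof}

Let $P$ be the set of primes $p$ such that $D_p$ fixes $F$ and $\cO^\times\mu_p$ surjects onto $(\cO/p)^\times$. Let $R$ be the ring obtained from $\cO$ by inverting all primes in $P$.

\begin{lemma}\label{lem:cheb}
Every prime $q$ of $R$ is small.
\end{lemma}

\begin{proof}
Let $u$ be a member of a basis of $\cO^\times$ modulo torsion. For a prime number $l\mid\ell m$, let $L_l$ be the splitting field of $X^l-u$ over $K$. This polynomial is irreducible, because $u$ is not an $l$-th power in $K$. If $p\nmid l$ does not split completely in $L_l$, then $u$ generates $(\cO/p)^\times$ modulo $l$-th powers. So $P$ contains almost all primes that split completely in none of the $L_l$.

Suppose that $q$ is not small. Then some character $\psi$ of prime order of $(\cO/q)^\times/\cO^\times$ kills the generators of all $p\in P$. This quotient is the ray class group of $\cO$ modulo $q$. By class field theory, $\psi$ is a character of $\operatorname{Gal}(\overline K/K)$ that kills the Frobenius elements of all $p\in P$. By Chebotarev's theorem, we obtain a contradiction once we find $\sigma\in\operatorname{Gal}(\overline K/K)$ that is nontrivial on every $L_l$ and has $\psi(\sigma)\neq1$.

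For $l\mid m$, the field $L_l$ is cut out by a character of order $l$. Consider the finite abelian quotient defined by these characters and $\psi$. On each Sylow subgroup at most two of the characters are nontrivial, and no group is a union of two proper subgroups. So some $\sigma$ lies in none of their kernels. If $\ell\mid m$, we are done. If $\ell\nmid m$, then $K(u^{1/\ell})$ has degree $\ell$ and contains no primitive $\ell$-th root of unity, so $L_\ell/K$ is not abelian. Multiplying $\sigma$ by a commutator if necessary, we make it nontrivial on $L_\ell$ as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:second}]
For a finite set $P'\subseteq P$, let $\cG(P')\leq\Ghat$ be the open subgroup of elements whose image in $G(\Ad)$ is integral outside $P'$. The group $G(\cO)$ is dense in $\cG(\emptyset)$, so $F$ vanishes there. Suppose that $F$ vanishes on $\cG(P')$ and let $p\in P\setminus P'$. We apply Lemma \ref{lem:oneprime} to the ring $\cO$, the groups $D_p$ and $\cG(P'\cup\{p\})$, and an alcove containing $o_p$. This is possible because $\alpha(D_p)=\mu_p$ for all $\alpha$. We get
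\[
\Z[\cG(P'\cup\{p\})]F\subseteq\Z[\cG(P')]F .
\]
Evaluating at $1$ shows that $F$ vanishes on $\cG(P'\cup\{p\})$. By induction, $F$ vanishes on $G(R)$. By Lemma \ref{lem:cheb} and Corollary \ref{cor:small}(2), we have $\St=\Z[G(R)][\Sigma]$. Hence $\lambda=0$.
\end{proof}

\section{The top-degree cohomology}\label{sec:top}

In this section we prove Theorem \ref{thm:top}, so $\cO$ has infinitely many units and arbitrary class number $h$. The idea is to split an invariant functional on $\St$ into contributions of single chambers, using difference operators at auxiliary primes.

Let $\cF$ be the $G(\Ad)$-module of all functions $G(\Ohat)\backslash G(\Ad)\to\CC$. These functions are locally constant on $G(\Ad)$, so their stabilizers are closed. By strong approximation and Theorem \ref{thm:pres}, the space $\operatorname{Hom}_{G(\cO)}(\St,\CC)$ is isomorphic to the space of symbols in $\cF$. Let $F$ be such a symbol.

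Let $\cX$ be the character group of $T(\Ad)/T(K)T(\Ohat)$. For $\chi\in\cX$, put $\chi_\alpha=\chi\circ\alpha^\vee$ and $\Phi_\chi=\{\alpha:\chi_\alpha=1\}$. If $\alpha\in\Phi_\chi$, then $\sigma_\alpha\chi=\chi$. Let $\cX^+$ be the set of $\chi$ such that $\Phi_\chi$ contains no simple root. The simple coroots identify $\cX$ with the character group of $\operatorname{Cl}(\cO)^r$, so $|\cX^+|=(h-1)^r$.

\begin{lemma}\label{lem:eigen}
We have $F=\sum_{\chi\in\cX}F_\chi$, where $T(\Ad)$ acts on $F_\chi$ by $\chi$. For each $\chi$ and each root $\alpha$, there is a decomposition
\begin{equation}\label{eq:split}
F_\chi=f_\alpha+f_{-\alpha}
\end{equation}
in $\cF$ such that $x_{\pm\alpha}(\Ad)$ fixes $f_{\pm\alpha}$ and $\alpha^\vee(\Ad^\times)$ acts on both summands by $\chi_\alpha$.
\end{lemma}

\begin{proof}
Choose representatives $g$ of the double cosets $G(\Ohat)g\varphi_\alpha(\SL_2(\Ad))$, and apply Lemma \ref{lem:potential} to $x\mapsto F(g\varphi_\alpha(x))$ and $\Delta=\SL_2(K)\cap\varphi_\alpha^{-1}(g^{-1}G(\Ohat)g)$. The resulting potential is left $\Delta$-invariant by Lemma \ref{lem:fab}. By strong approximation it defines a function on the double coset. Together these functions form an $\alpha$-potential $f\in\cF$ of $F$, which is fixed by the closure $x_\alpha(\Ad)$ of $X_\alpha$.

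Let $e$ denote averaging over $T(\cO_p)$. Then $ef$ is an $\alpha$-potential of $eF$ for each $\alpha$, so $eF$ is a symbol. It agrees with $F$ at all elements that are integral at $p$. By Corollary \ref{cor:small}(1), $eF=F$. So $T(K)T(\Ohat)$ fixes $F$, which gives the first assertion.

Each $F_\chi$ is a linear combination of $T(\Ad)$-translates of $f-w_\alpha f$. It is therefore a sum of two functions fixed by $\alpha^\vee(K^\times)$ and by $x_\alpha(\Ad)$ and $x_{-\alpha}(\Ad)$, respectively. Average both over $\alpha^\vee(\Ohat^\times)$ and project to the $\chi_\alpha$-eigenspace of the class group.
\end{proof}

A \emph{sign set} for $\chi$ is a subset $\Theta\subseteq\Phi\setminus\Phi_\chi$ that contains exactly one root from each pair $\pm\alpha\notin\Phi_\chi$. For a finite set $Q$ of primes, let $\Ad^Q$ be the restricted product over the primes outside $Q$.

\begin{lemma}\label{lem:signs}
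There is a unique decomposition $F_\chi=\sum_\Theta F_{\chi,\Theta}$, indexed by the sign sets, such that $F_{\chi,\Theta}\in\cF$ is a $\chi$-eigenvector fixed by $x_\alpha(\Ad)$ for all $\alpha\in\Theta$. For a suitable finite set $Q$, the restriction of each $F_{\chi,\Theta}$ to $G(\Ad^Q)$ has, for every root, a decomposition as in \eqref{eq:split} with $\Ad^Q$ in place of $\Ad$.
\end{lemma}

\begin{proof}
Let $\alpha\notin\Phi_\chi$. There are infinitely many primes $q$ whose uniformizer $\pi\in K_q^\times\leq\Ad^\times$ satisfies $\chi_\alpha(\pi)\neq1$. For these, put
\[
\partial_{\alpha,q}=\frac{x_{-\alpha}(\pi^{-1})-1}{\chi_\alpha(\pi^{-1})-1}\in\CC[G(K_q)].
\]
This operator kills functions fixed by $x_{-\alpha}(K_q)$. Suppose instead that $f\in\cF$ is fixed by $x_\alpha(K_q)$ and that $\alpha^\vee(K_q^\times)$ acts on it by $\chi_\alpha$. Since $x_{-\alpha}(\pi^{-1})\in G(\cO_q)\alpha^\vee(\pi^{-1})x_\alpha(K_q)$, we then have $(\partial_{\alpha,q}f)(g)=f(g)$ for all $g$ that are integral at $q$.

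Given $g\in G(\Ad)$, choose such a prime $q_\alpha=q_{-\alpha}$ for each pair $\pm\alpha\notin\Phi_\chi$, so that these primes are distinct and $g$ is integral at all of them. Operators at different primes commute. So any decomposition as in the statement must satisfy
\begin{equation}\label{eq:formula}
F_{\chi,\Theta}(g)=\Bigl(\prod_{\alpha\in\Theta}\partial_{\alpha,q_\alpha}F_\chi\Bigr)(g),
\end{equation}
which proves uniqueness.

For existence, take \eqref{eq:formula} as the definition. By \eqref{eq:split}, for any $\alpha\in\Theta$ its right-hand side equals
\begin{equation}\label{eq:formula2}
\Bigl(\prod_{\beta\in\Theta\setminus\{\alpha\}}\partial_{\beta,q_\beta}f_\alpha\Bigr)(g).
\end{equation}
So it does not depend on $q_\alpha$, and hence on none of the choices. Summing over the two signs of one pair $\pm\alpha$ at a time shows in the same way that $\sum_\Theta F_{\chi,\Theta}=F_\chi$. An element of $G(\Ad)$ that is trivial at almost all primes commutes with the operators, for a suitable choice of the $q_\alpha$. So \eqref{eq:formula} and \eqref{eq:formula2} give the required behaviour under such elements of $T(\Ad)$ and $x_\alpha(\Ad)$, and these elements are dense.

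Finally, fix one choice of the primes $q_\alpha$ for each $\chi$ and let $Q$ contain them all. The operators then commute with $G(\Ad^Q)$, and applying them to \eqref{eq:split} proves the last assertion.
\end{proof}

By uniqueness, $F_{\chi,\Theta}$ depends linearly on $F$, and
\begin{equation}\label{eq:weyl}
w_\alpha F_{\chi,\Theta}=-F_{\sigma_\alpha\chi,\sigma_\alpha\Theta}.
\end{equation}
Fix $Q$ as in Lemma \ref{lem:signs}. We let $G(K)$ act on functions on $G(\Ad^Q)$ through the diagonal embedding.

\begin{lemma}\label{lem:three}
Let $E$ be the restriction of $F_{\chi,\Theta}$ to $G(\Ad^Q)$ and let $\alpha$ be a root. Then $E$ is fixed by $x_\alpha(\Ad^Q)$, or it is fixed by $x_{-\alpha}(\Ad^Q)$, or
\[
E=x_\alpha(t)E+x_{-\alpha}(t^{-1})E\qquad\text{for all }t\in(\Ad^Q)^\times.
\]
\end{lemma}

\begin{proof}
We may assume that $\alpha\in\Phi_\chi$. Write $E=f^++f^-$, where $f^\pm$ is fixed by the $\Ad^Q$-points of $x_{\pm\alpha}$ and of $\alpha^\vee$. If $\sigma_\alpha\Theta=\Theta$, then $w_\alpha E=-E$ by \eqref{eq:weyl}. So $E=f-w_\alpha f$ for $f=\frac12(f^+-w_\alpha f^-)$, and the third alternative follows as in Section \ref{sec:symbols}.

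Otherwise there is $\beta\in\Theta$ with $\gamma=-\sigma_\alpha\beta\in\Theta$. Then $\beta+\gamma=k\alpha$ with $k=\langle\beta,\alpha^\vee\rangle\neq0$. Replacing $\alpha$ by $-\alpha$ if necessary, we assume that $k>0$, and show that $X_\alpha$ fixes $E$. This suffices by density. We use the following consequence of the Mal'cev correspondence: a subgroup of a unipotent group over $K$ that contains $\exp(V_i)$ for some $K$-subspaces $V_i$ of the Lie algebra contains the exponential of the Lie algebra they generate. In particular, the roots whose root groups lie in a given subgroup of $G(K)$ form a closed set. This settles the case $k=1$.

Let $k\geq2$. Then $X_\alpha$ commutes with $X_\beta$ and $X_\gamma$. For $x\in\SL_2(K)$ with $(x\infty,x0)=(\xi,\eta)$, put
\[
f^+_\xi=\varphi_\alpha(x)f^+,\qquad f^-_\eta=\varphi_\alpha(x)f^-,\qquad Y_\xi=\varphi_\alpha(x)\langle X_\beta,X_\gamma\rangle\varphi_\alpha(x)^{-1}.
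\]
Each of these depends only on the indicated point, and $Y_\xi$ fixes $f^+_\xi+f^-_\eta$ for all $\eta\neq\xi$. So $v=f^-_{1}-f^-_{-1}$ is fixed by the group $Y$ generated by all $Y_\xi$ with $\xi\neq\pm1$. Taking $\xi=\infty,0$ shows that $Y$ contains $X_{\pm\beta}$ and $X_{\pm\gamma}$. It also contains $x_{-\alpha}(t)X_\beta x_{-\alpha}(-t)$ for all $t\neq\pm1$. These groups lie in a common unipotent group, and their Lie algebras span the root spaces of $\beta,\beta-\alpha,\dots,\beta-k\alpha$. So $Y$ contains the corresponding root groups. Since
\[
-\alpha=(\beta-\alpha)-\beta\quad\text{and}\quad\alpha=(\beta-(k-1)\alpha)+\gamma,
\]
it contains $\varphi_\alpha(\SL_2(K))$. An element exchanging $1$ and $-1$ gives $v=-v$, so $v=0$. By double transitivity, $f^-_\eta$ is independent of $\eta$. Hence $X_\alpha$ fixes $f^-$, and therefore $E$.
\end{proof}

\begin{lemma}\label{lem:determined}
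If $F_{\chi,\Theta}(1)=0$ for all $\chi$ and $\Theta$, then $F=0$.
\end{lemma}

\begin{proof}
Let $E$ be as in Lemma \ref{lem:three}. We show by induction on a finite set $P$ of primes that $E$ vanishes on elements integral outside $P$. For $P=\emptyset$ this is the assumption. Let $g$ be integral outside $P\cup\{p\}$, and let $c\subset\cA_p$ be an alcove containing $o_p$. We induct on the gallery distance from $g_p\cA_p$ to $c$. If it is zero, then $g_p\in G(\cO_p)T(K_p)$, and $E(g)=0$ because $E$ is an eigenvector of $T(K_p)$. Otherwise, choose $\alpha$ and $t_0$ as in the proof of Lemma \ref{lem:oneprime}. Let $t$ be the idele with component $t_0$ at $p$ and $1$ elsewhere. By induction, $E$ vanishes at $gx_\alpha(t)$ and at $gx_{-\alpha}(t^{-1})$. In each case of Lemma \ref{lem:three} we get $E(g)=0$.

So $F$ vanishes on $G(\Ad^Q)$, and hence on $G(R)$, where $R\subseteq K$ is the semilocal ring of elements integral at $Q$. Now apply Corollary \ref{cor:small}(2).
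\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
We show that the map
\[
F\longmapsto\bigl(F_{\chi,\Phi^+\setminus\Phi_\chi}(1)\bigr)_{\chi\in\cX^+}
\]
is an isomorphism from the space of symbols in $\cF$ to $\CC^{\cX^+}$.

Let $F\neq0$. By Lemma \ref{lem:determined}, some $F_{\chi,\Theta}(1)$ is nonzero. Let $\mathcal C$ be the open cone on which all roots of $\Theta$ are positive. Suppose that $\mathcal C$ is empty. Then $-\alpha$ is a sum of elements of $\Theta$ for some $\alpha\in\Theta$. A root that is a sum of elements of a closed set belongs to that set, so $X_\alpha$ and $X_{-\alpha}$ both fix $F_{\chi,\Theta}$. By density, so does $\alpha^\vee(\Ad^\times)$, contradicting $\chi_\alpha\neq1$.

Thus $\mathcal C$ is a region of the hyperplane arrangement of $\Phi\setminus\Phi_\chi$. If the hyperplane of some $\alpha\in\Phi_\chi$ met $\mathcal C$, then $\sigma_\alpha$ would preserve $\chi$ and $\Theta$, and \eqref{eq:weyl} would give $F_{\chi,\Theta}(1)=0$. So $\mathcal C$ is a single Weyl chamber, and none of its walls belongs to $\Phi_\chi$. By \eqref{eq:weyl}, we may assume that it is the fundamental chamber. Then $\chi\in\cX^+$ and $\Theta=\Phi^+\setminus\Phi_\chi$. This proves injectivity.

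For surjectivity, we use the functionals that come from the quotient of the Tits building by $G(\cO)$, as in \cite{CFP,BH}. Let $U$ be the unipotent radical of the standard Borel subgroup. For $\psi\in\cX^+$, define $f\in\cF$ by $f(ktu)=\psi(t)$ for $k\in G(\Ohat)$, $t\in T(\Ad)$ and $u\in U(\Ad)$. Then $F=\sum_{w\in W}\sgn(w)wf$ is a symbol, because the terms with $\alpha\in w\Phi^+$ add up to an $\alpha$-potential. The function $wf$ is a $w\psi$-eigenvector fixed by the root groups of $w\Phi^+$. By uniqueness, it contributes to $F_{\chi,\Phi^+\setminus\Phi_\chi}$ with $\chi\in\cX^+$ only if $w\psi=\chi$ and $w\Phi^+$ contains all simple roots, that is, only if $w=1$ and $\chi=\psi$. So $F$ maps to the basis vector indexed by $\psi$.
\end{proof}

\section{A principal ideal domain where integral generation fails}\label{sec:example}

In this last section we prove Theorem \ref{thm:example}. We enlarge a polynomial ring by adjoining generic B\'ezout coefficients and generic division chains. A class in fourth cohomology survives this process and detects an apartment that is not a sum of integral ones.

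Fix $\Qbar\subset\CC$. For a finitely generated $\Qbar$-algebra $A$, let $X_A$ be its space of complex points. We use Deligne's weight filtration $W_\bullet$, with which morphisms of mixed Hodge structures are strictly compatible \cite{Del}.

\begin{definition}
We call $A$ \emph{admissible} if it is smooth and factorial and $H^1(X_A;\R)=0$. An inclusion $A\subseteq A'$ of admissible algebras is an \emph{admissible extension} if prime elements of $A$ remain prime in $A'$ and the map $H^4(X_A;\R)/W_5\to H^4(X_{A'};\R)/W_5$ is injective.
\end{definition}

All units of an admissible algebra are constant. Indeed, for a nonconstant unit $u$ the form $du/u$ has a nonzero residue on a smooth compactification.

\begin{lemma}\label{lem:bezout}
Let $A$ be admissible and let $a,b\in A$ be coprime. Then $A'=A[x,y]/(ax+by-1)$ is an admissible extension.
\end{lemma}

\begin{proof}
The locus $Z=\{a=b=0\}$ is empty or of codimension two, and $\operatorname{Spec}A'$ is a Zariski locally trivial bundle of affine lines over its complement. Hence $A'$ is smooth with trivial Picard group, primes remain prime, and $H^*(X_{A'})=H^*(X_A\setminus Z)$. Removing $Z$ does not change $H^1$. On $H^4$, the kernel of restriction is spanned by the classes of the components of $Z$, which have weight $4$. The assertion follows from strictness.
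\end{proof}

\begin{lemma}\label{lem:chain}
Let $A$ be admissible and let $(a,b)\in A^2$ be unimodular. There is an admissible extension $A'$ such that $(a,b)$ lies in the $E_2(A')$-orbit of $(1,0)$.
\end{lemma}

\begin{proof}
With variables $q_i$, put $r_{-1}=a$, $r_0=b$ and $r_i=r_{i-2}+q_ir_{i-1}$. For $\kappa\in\Qbar^\times$, let $A_j=A[q_1,\dots,q_j]/(r_j-\kappa)$. Over $A_j$, elementary operations take $(a,b)$ to a pair with a unit entry, and hence to $(1,0)$. We will take $A'=A_n$ for a large $n\geq6$ and a value of $\kappa$ for which $A_n$ is smooth. Such a value exists for every $n$ by generic smoothness.

\emph{Primes.} Work first over a residue field of $A$. Consecutive $r_i$ generate the unit ideal and $r_1\neq0$. So for $i\geq2$ the polynomial $r_i$ has degree one in $q_i$ and is irreducible. For $j\geq4$, the polynomial $r_{j-2}-\kappa$ is nonzero and does not involve $q_{j-1}$, so it is prime to $r_{j-1}$. Hence $r_j-\kappa$ is irreducible. It follows that for $j\geq 4$ the algebra $A_j$ is flat over $A$ with nonempty integral fibres. So $A_j$ is a domain, as is $A_j/(f)$ for every prime $f\in A$.

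\emph{Admissibility.} We have $A_n/(r_{n-1})\cong A_{n-2}[q_n]$, so $r_{n-1}$ is prime in $A_n$. The ring
\[
A_n[r_{n-1}^{-1}]=A[q_1,\dots,q_{n-1}][r_{n-1}^{-1}]
\]
is factorial, so $A_n$ is factorial by Nagata's criterion. As $r_{n-1}$ is also prime in $A[q_1,\dots,q_{n-1}]$, the first cohomology of this localization is spanned by a multiple of $dr_{n-1}/r_{n-1}$. The group $H^1(X_{A_n};\R)$ injects into it and consists of classes without residue along $r_{n-1}=0$. So it is zero.

\emph{Fourth cohomology.} Complete the row $(a,b)$ to $g\in\SL_2(A)$, viewed as a map $X_A\to\SL_2(\CC)\simeq S^3$. Its homotopy fibre $\Lambda$ sits in a principal fibration $\Omega S^3\to\Lambda\to X_A$. The cohomology of $\Omega S^3$ vanishes in odd degrees and $H^1(X_A;\R)=0$. So the Serre spectral sequence shows that $H^4(X_A;\R)$ injects into $H^4(\Lambda;\R)$. Hence there is a map from a finite complex $Y\to X_A$ that is injective on $H^4(-;\R)$ and on which $g$ is null-homotopic.

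Let $\mathcal R$ be the Banach algebra of continuous functions $Y\to\CC$. The subgroup $E_2(\mathcal R)$ contains all matrices of $\SL_2(\mathcal R)$ with an invertible entry. It is therefore open and contains the identity component, hence $g|_Y$. So there are $q_1,\dots,q_k\in\mathcal R$ for which $(r_{k-1},r_k)$ is a nonzero constant pair. For any $n\geq k+2$ and any $\kappa$, we can choose constants $q_{k+1},\dots,q_n$ with $r_n=\kappa$. Then $Y\to X_A$ lifts to $X_{A_n}$, so $H^4(X_A;\R)\to H^4(X_{A_n};\R)$ is injective. By strictness, it is injective modulo $W_5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Start with $A^{(0)}=\Qbar[y_1,y_2,y_3]$ and apply Lemma \ref{lem:bezout} to $(y_2,y_3)$ and then to $(y_1,y_3)$. This gives an algebra $A^{(2)}$ whose space of complex points is an affine bundle over $U_1\cap U_2\subset\CC^3$, where
\[
U_1=\{(y_2,y_3)\neq0\}\quad\text{and}\quad U_2=\{(y_1,y_3)\neq0\}.
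\]
At each later stage, take a nonzero pair of elements, divide it by its greatest common divisor, and apply Lemmas \ref{lem:bezout} and \ref{lem:chain}. All rings are countable, so we can arrange that every nonzero pair in $R=\bigcup A^{(i)}$ is treated. Then $R$ is factorial and every ideal with two generators is principal, so $R$ is a principal ideal domain. Moreover, $R^\times=\Qbar^\times$ and $\SL_2(R)=E_2(R)$. By Lemma \ref{lem:necessary}, it remains to show that $[-]$ is not surjective for $G=\SL_3$.

Let $\mathcal Y$ be the space of pairs $(v,\xi)$ of a nonzero vector and a nonzero covector of $\CC^3$ with $\xi(v)=0$. The pairs of norm one form a copy of $\operatorname{SU}(3)$. Its two projections to $S^5$ are $S^3$-bundles and induce isomorphisms on $H^5$. So there are rotation invariant volume forms $\omega,\omega'$ on the two spheres and a $4$-form $\eta$ on $\operatorname{SU}(3)$ with $d\eta=v^*\omega-\xi^*\omega'$. We average $\eta$ over the two circle actions and extend all three forms by radial projection. They are then invariant under rescaling $v$ and $\xi$ by constants.

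A chamber $c$ of the building of $\SL_3(K)$ is a line in a plane. It is given by a unimodular vector $v$ and a unimodular covector $\xi$ over $R$, each unique up to a constant. For large $i$ these define a map $X_{A^{(i)}}\to\mathcal Y$. Let $\theta(c)$ be the pullback of $\eta$. Then $d\theta(c)=v^*\omega-\xi^*\omega'$ is a difference of two terms, each depending on only one vertex of $c$. So $\theta$ takes cycles to closed forms and induces a homomorphism
\[
\theta\colon\St\longrightarrow\varinjlim_i H^4(X_{A^{(i)}};\R)/W_5 .
\]
For $g\in\SL_3(A^{(i)})$, the form $\theta(g[\Sigma])$ is the pullback along $g$ of a closed $4$-form on $\SL_3(\CC)$. Since $H^4(\SL_3(\CC);\R)=0$, the map $\theta$ kills all integral apartment classes.

Now consider the apartment of the basis $e_1$, $e_2$, $y=(y_1,y_2,y_3)$. Its planes are given by the covectors $(0,0,1)$, $\xi_1=(0,y_3,-y_2)$ and $\xi_2=(y_3,0,-y_1)$. All six chambers are thus defined on $U_1\cap U_2$. For the four chambers whose line is spanned by $e_1$ or $e_2$, the map to $\operatorname{SU}(3)$ is constant or factors through $S^3$. These contribute zero. The other two give maps $f_j=(y,\xi_j)\colon U_j\to\mathcal Y$. Here $d(f_j^*\eta)=\omega$, because the radial projection of $\xi_j$ factors through $S^3$. So $\theta$ maps the apartment class to
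\[
\pm[f_1^*\eta-f_2^*\eta]\in H^4(U_1\cap U_2;\R)=H^4(X_{A^{(2)}};\R).
\]
The Mayer--Vietoris coboundary takes this class to $\pm[\omega]$, which generates $H^5(U_1\cup U_2;\R)=H^5(\CC^3\setminus\{0\};\R)$. This group is pure of weight $6$, so our class does not lie in $W_5$. All extensions are admissible, so it remains nonzero in the limit. Hence this apartment class is not in the image of $[-]$.
\end{proof}

\end{document}
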